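\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shG}{\mathcal{G}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shQ}{\mathcal{Q}}
\newcommand{\shV}{\mathcal{V}}
\newcommand{\shW}{\mathcal{W}}
\newcommand{\fib}{\mathfrak{f}}
\newcommand{\Spec}{\operatorname{Spec}}
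\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title[Strongly semistable reduction on arbitrary curves]
{On the primes of strongly semistable reduction on an arbitrary curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On every smooth projective curve of genus $g\geq 2$ in characteristic zero, and for every $N\geq 3$, we construct a semistable vector bundle whose reduction modulo a large prime $p$ is strongly semistable if and only if $p\equiv\pm1 \bmod N$. For the other large primes already the first Frobenius pull-back is not semistable. The bundle is the restriction of a bundle on the universal curve of genus $g$. It follows unconditionally that on each fixed curve of genus at least two over a number field, the density of the primes where strong semistability fails can be arbitrarily close to one.
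\end{abstract}

\maketitle

\section*{Introduction}

Let $C\to\Spec R$ be a smooth projective relative curve over a finitely generated domain of characteristic zero, and let $\shE$ be a vector bundle on $C$ which is semistable on the generic fiber. Denote by $S$ the set of primes of positive residue characteristic at which $\shE$ is strongly semistable, that is, at which all its Frobenius pull-backs are semistable. Miyaoka \cite[Problem 5.4]{miyaoka} asked whether $S$ is dense in $\Spec R$. Shepherd-Barron \cite{shepherdbarron} asked whether, over a number field, the complement of $S$ is finite or at least of density zero. Both questions have a positive answer in genus $0$ and $1$, where semistable bundles are strongly semistable.

Brenner \cite{brennermiyaoka} answered Shepherd-Barron's question negatively with the bundle $\Syz(X^2,Y^2,Z^2)$ on Fermat curves. Assuming that there are infinitely many Sophie Germain primes, he also showed that the density of the complement of $S$ comes arbitrarily close to one as the degree of the curve grows. The syzygy bundles $\Syz(X^a,Y^a,Z^a)$ are by now well understood. Using work of Han \cite{han} and Monsky, their strong semistability was determined by Brinkmann and Kaid \cite{brinkmannkaid} on Fermat curves and by Trivedi \cite{trivedi} on trinomial curves; for large $p$ it depends on congruence conditions. Sheng, Zhang and Zuo \cite{szz} studied Frobenius instability on quaternionic Shimura curves. We refer to \cite{langersurvey} for a survey, and to Langer's recent paper \cite{langerreduction} for higher dimensions, where the examples of Frobenius instability are again built from the Fermat quintic.

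All these examples use a special curve. It seems to have been unknown whether the phenomenon occurs on an arbitrary curve of genus at least two, for instance on the generic one, and how small $S$ can be once such a curve is fixed.

We show that it occurs on every curve, and we determine $S$ exactly for our bundles. Given $g\geq2$ and $N\geq 3$, we construct an integer $M$ and a vector bundle on the universal curve of genus $g$ over $\ZZ[1/M]$ with the following properties (Theorem \ref{main}). It is semistable on every geometric fiber. On every fiber of characteristic $p\equiv\pm1\bmod N$ it is strongly semistable. On every other fiber of positive characteristic its first Frobenius pull-back is not semistable. For any curve of genus $g$ over $\QQ$ we thus get a set $S$ of density exactly $2/\varphi(N)$. So Shepherd-Barron's question has a positive answer for all bundles on a given curve if and only if the genus is at most one. Over $\CC$ the bundle can also be chosen stable (Corollary \ref{stable}). The price is that our bundles have large rank. Miyaoka's problem itself is not decided here, since our sets $S$ are infinite.

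The bundles come from the $SU(2)$ quantum representations of mapping class groups. Such a representation gives a flat bundle on all curves of genus $g$ at once, so we can let the curve degenerate to a union of three-pointed lines. There the bundle breaks up into pieces of rank at most two, which we treat on a Fermat curve in Section \ref{fermat}. Instability does not usually pass from a special fiber to the other fibers. For flat bundles and large $p$ it does, as we deduce in Section \ref{surface} from Langer's Bogomolov inequality \cite{langerbogomolov}.

Koberda and Santharoubane \cite{ks} showed that quantum representations have infinite image on surface groups. Masbaum \cite{masbaum} used the two-dimensional representations of the four-holed sphere to find elements of infinite order. The Hodge structures on the Galois conjugates of quantum representations, due to Deroin and Eynard \cite{de} and Godfard \cite{godfard}, are a characteristic zero counterpart of our result; we do not use them. Degeneration to three-pointed lines is a familiar tool for Frobenius-destabilized bundles in a fixed characteristic, through the work of Mochizuki and Osserman, see \cite{osserman}.

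\section{Bundles of rank two on Fermat curves}\label{fermat}

Curves are smooth, projective and geometrically connected unless we say otherwise, and $F$ denotes the absolute Frobenius. Finitely many complex varieties, morphisms and bundles have a model over a finitely generated subring $A\subset\CC$. A \emph{reduction} is the base change along a homomorphism $A\to k$, where $k$ is any algebraically closed field of characteristic $p>0$. We keep the same letters for the reduced objects. A statement holds for \emph{almost all reductions} if it holds for all reductions of a suitable model. Our statements are insensitive to extensions of $k$. By Chevalley's theorem they then hold, for any given model, over a non-empty open subset of $\Spec A$.

We use the following standard facts, see \cite{hl}, \cite{miyaoka}, \cite{rr}.
\begin{itemize}
\item[(S1)] Semistability is open in families. In particular, a bundle on a complex curve is semistable if and only if almost all its reductions are.
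\item[(S2)] Let $\phi$ be a finite separable morphism of regular integral projective curves over a field. Then $\shE$ is semistable if and only if $\phi^*\shE$ is. This applies to the reductions of a finite morphism of complex curves as soon as $p>\deg\phi$.
\item[(S3)] An extension of two bundles of degree zero is semistable if and only if both are.
\item[(S4)] Duals and tensor products preserve semistability in characteristic zero and strong semistability in characteristic $p$. If $\End\shE$ is semistable, then so is $\shE$.
\end{itemize}
The \emph{flat bundle} of a complex local system $\LL$ on a smooth projective variety is the algebraic vector bundle with analytification $\LL\otimes_\CC\shO$. Its Chern classes are numerically trivial.

Let $k$ be an algebraically closed field in which $n$ is invertible, and let $\Phi$ be the Fermat curve $X^n+Y^n=Z^n$ over $k$. The map $\phi=(X^n:Z^n):\Phi\to\PP^1$ is a Galois cover with group $G=\mu_n^2$, branched over the three points $z_1,z_2,z_3=0,1,\infty$. We have $\phi^*z_i=nR_i$ with $R_i$ reduced. For $c=(c_1,c_2,c_3)\in(\frac1n\ZZ)^3$ let $\shO(c)=\shO_\Phi(\sum nc_iR_i)$, with its natural $G$-action. Then
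\begin{equation}\label{invariants}
\deg\shO(c)=n^2\sum c_i,\qquad (\phi_*\shO(c))^G\cong\shO_{\PP^1}\Big(\sum\lfloor c_i\rfloor\Big),
\end{equation}
and $\omega_\Phi\cong\shO(-1-\frac1n,1-\frac1n,1-\frac1n)$ equivariantly.

The generic stalk of an equivariant bundle has a basis of invariant vectors. Hence every equivariant line bundle is isomorphic to some $\shO(c)$, and every equivariant bundle $\shV$ has a filtration with such quotients. The classes in $\frac1n\ZZ/\ZZ$ of the numbers $c_i$ which occur are called the \emph{exponents} of $\shV$ at $z_i$. They record the characters by which the stabilizer of a point of $R_i$ acts on the fiber. Taking invariants is exact, so \eqref{invariants} gives
\begin{equation}\label{euler}
\dim H^0(\shV)^G-\dim H^1(\shV)^G=\frac{\deg\shV}{n^2}+\rk\shV-\sum_\lambda\{\lambda\},
\end{equation}
where $\lambda$ runs through all exponents at the three points and $\{\lambda\}\in[0,1)$ is the fractional part.

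For $\alpha=(\alpha_1,\alpha_2,\alpha_3)$ put $\theta_i=\pi\alpha_i$ and
\begin{equation}\label{delta}
\begin{split}
\delta(\alpha)&=1-\cos^2\theta_1-\cos^2\theta_2-\cos^2\theta_3+2\cos\theta_1\cos\theta_2\cos\theta_3\\
&=\big(\cos(\theta_1-\theta_2)-\cos\theta_3\big)\big(\cos\theta_3-\cos(\theta_1+\theta_2)\big).
\end{split}
\end{equation}
The next two statements are in essence Han's criterion \cite{han}, \cite{monsky}. We prove them in the form which we need.

\begin{lemma}\label{triangle}
Let $\shW$ be an equivariant bundle of rank two on $\Phi$ with equivariantly trivial determinant and with exponents $\pm\alpha_i/2$ at $z_i$, where $\alpha_i\notin\ZZ$. Suppose that $\shW$ has an equivariant connection for which no line subbundle of positive degree is horizontal. Then $\shW$ is semistable if and only if $\delta(\alpha)\geq0$.
\end{lemma}

\begin{proof}
We may change the sign of $\alpha_i$ and add even integers to it, so we assume $0<\alpha_i<1$. By the second line of \eqref{delta}, the condition $\delta(\alpha)\geq0$ is then equivalent to
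\begin{equation}\label{tetra}
\alpha_i\leq\alpha_j+\alpha_l\ \text{ for }\{i,j,l\}=\{1,2,3\},\qquad \alpha_1+\alpha_2+\alpha_3\leq2 .
\end{equation}
For signs $\epsilon_i=\pm1$ and $m\in\ZZ$ consider
\[
\shL=\shO(m+\epsilon_1\alpha_1/2,\ \epsilon_2\alpha_2/2,\ \epsilon_3\alpha_3/2),
\]
which has degree $n^2(m+\frac12\sum\epsilon_i\alpha_i)$. Let $t$ be the number of positive signs. The inequalities \eqref{tetra} say that $\deg\shL\leq0$ whenever $(t,m)=(1,0)$ or $(3,-1)$.

The exponents of $\shW\otimes\shL^{-1}$ at $z_i$ are $0$ and $-\epsilon_i\alpha_i$. Their fractional parts add up to $t-\sum\epsilon_i\alpha_i$, so the right hand side of \eqref{euler} for this bundle is $2-2m-t$. For $(t,m)=(1,0)$ or $(3,-1)$ we therefore get a non-zero map $\shL\to\shW$. Hence semistability implies \eqref{tetra}.

Suppose now that $\shW$ is not semistable. Its line subbundle of positive degree is unique, hence equivariant, and so it is one of the bundles $\shL$. It is not horizontal, so the connection induces a non-zero equivariant $\shO_\Phi$-linear map $\shL\to\shL^{-1}\otimes\omega_\Phi$. We have $\lfloor1-\frac1n-\alpha_i\rfloor=0$ and $\lfloor1-\frac1n+\alpha_i\rfloor=1$. By \eqref{invariants}, the invariant direct image of $\shL^{-2}\otimes\omega_\Phi$ has degree $1-2m-t$. Thus $2m+t\leq1$. For $t=0$ this means $m\leq0$, and for $t=2$ it means $m\leq-1$; in both cases $\deg\shL<0$, which is excluded. So either $t=1$ and $m\leq0$, or $t=3$ and $m\leq-1$. Since $\deg\shL>0$, one of the inequalities \eqref{tetra} fails.
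\end{proof}

Let $P=\PP^1_\CC\setminus\{0,1,\infty\}$. If the three local monodromies of a local system $\WW$ on $P$ have order dividing $n$, then $\phi^*\WW$ extends to an equivariant local system on the complex curve $\Phi$. We call its flat bundle $\shW$ the bundle \emph{associated} with $\WW$.

\begin{proposition}\label{ranktwo}
Let $\WW$ have rank two and trivial determinant, and let the monodromy around $z_i$ have eigenvalues $\exp(\pm\pi\sqrt{-1}\,\alpha_i)$, where $\alpha_i\in\frac2n\ZZ\setminus\ZZ$. Suppose that $\delta(\alpha)\geq0$. Then the associated bundle $\shW$ is semistable, and the following holds for almost all reductions. If $\delta(p\alpha)<0$, then $F^*\shW$ is not semistable. If $\delta(p^e\alpha)\geq0$ for all $e$, then $\shW$ is strongly semistable.
\end{proposition}

\begin{proof}
The exponents of $\shW$ are $\pm\alpha_i/2$. In characteristic zero a horizontal line subbundle has degree zero, so $\shW$ is semistable by Lemma \ref{triangle}.

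For almost all reductions $\shW$ is semistable and $p\nmid n$. Then $F^{e*}\shW$ is equivariant with exponents $\pm p^e\alpha_i/2$, and $p^e\alpha_i\notin\ZZ$. For $e\geq1$ it carries the canonical connection of a Frobenius pull-back, which is equivariant. By Cartier descent its horizontal subbundles are pull-backs of subbundles of $F^{(e-1)*}\shW$. So if $F^{(e-1)*}\shW$ is semistable, Lemma \ref{triangle} shows that $F^{e*}\shW$ is semistable if and only if $\delta(p^e\alpha)\geq0$. Both claims follow.
\end{proof}

From now on we fix $N\geq3$ and take $n=2N$. We call a triple $(a,b,c)$ of non-negative integers \emph{interior} if $a+b+c$ is odd and at most $2N-5$, and each entry is smaller than the sum of the other two.

\begin{corollary}\label{pieces}
Let $(a,b,c)$ be interior and put $\alpha=(a+1,b+1,c+1)/N$. Let $\shW$ be associated with a local system of rank two with trivial determinant and local eigenvalues $\exp(\pm\pi\sqrt{-1}\,\alpha_i)$.
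\begin{enumerate}
\item The bundle $\shW$ is semistable, and it is strongly semistable for almost all reductions with $p\equiv\pm1\bmod N$.
\item For every $j\not\equiv\pm1\bmod N$ prime to $N$ there is an interior triple of the form $(a,a,1)$ for which $F^*\shW$ is not semistable for almost all reductions with $p\equiv j\bmod N$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $0<\alpha_i<1$ and \eqref{tetra} holds, so $\delta(\alpha)\geq0$. The integers $N\alpha_i$ have an even sum. By the first line of \eqref{delta}, $\delta(j\alpha)$ therefore depends only on $\pm j\bmod N$. Now (1) follows from Proposition \ref{ranktwo}.

For (2) we may assume that $2\leq j<N/2$. Put $\theta=\pi j/N$. The triple $(a,a,1)$ is interior for $1\leq a\leq N-3$, and for it the second line of \eqref{delta} gives
\[
\delta(j\alpha)=4\sin^2\theta\,\sin(a\theta)\,\sin((a+2)\theta).
\]
Let $h$ be the least integer with $h\theta>\pi$. Then $3\leq h\leq N/2+1\leq N-1$. For $a=h-2$ we have $0<a\theta<\pi<(a+2)\theta<2\pi$, and hence $\delta(j\alpha)<0$.
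\end{proof}

\begin{example}
For $N=5$ the interior triples are $(1,1,1)$ and the permutations of $(2,2,1)$. The first one has $\alpha=(\frac25,\frac25,\frac25)$, and its bundle is destabilized by the first Frobenius for large $p\equiv\pm2\bmod5$. These are the congruence classes found in \cite{brennermiyaoka} for $\Syz(X^2,Y^2,Z^2)$ on the Fermat quintic.
\end{example}

\section{Flat bundles on a fibered surface}\label{surface}

For a torsion-free sheaf $\shG$ of rank $r$ on a smooth projective surface let $\Delta(\shG)=2rc_2-(r-1)c_1^2=c_1^2-2r\operatorname{ch}_2$. We need two known results.

The first is Langer's Bogomolov inequality \cite[Theorem 1]{langerbogomolov}, for the zero Higgs field. Let $Y$ be a smooth projective surface over an algebraically closed field $k$ of characteristic $p$, which lifts to $W_2(k)$. If $\shG$ has rank $r<p$ and is slope semistable for an ample divisor, then $\Delta(\shG)\geq0$.

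The second is Kawamata's covering lemma \cite[Proposition 4.1.12]{lazarsfeld}. Let $\sum D_i$ be a simple normal crossing divisor on a smooth complex projective variety $X$, and let $m_i$ be positive integers. Then there is a finite surjective morphism $\psi:Y\to X$ from a smooth variety such that $\psi^*D_i=m_iD_i'$ with smooth, possibly disconnected, divisors $D_i'$.

If a smooth projective surface maps onto a curve, we write $\fib$ for the numerical class of a fiber. Slope semistability with respect to the nef class $\fib$ is the same as semistability on the generic fiber. The following lemma is a variant of Moriwaki's relative Bogomolov inequality \cite{moriwaki}, with a lifting hypothesis in place of strong semistability.

\begin{lemma}\label{bogomolov}
Let $Y$ be a smooth projective surface over $k$ which lifts to $W_2(k)$ and maps onto a curve. Let $\shG$ be an $\fib$-semistable torsion-free sheaf of rank $r<p$. Then $\Delta(\shG)\geq0$.
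\end{lemma}

\begin{proof}
Suppose first that $\shG$ is $\fib$-stable, and let $H$ be ample. The non-zero subsheaves of smaller rank have $\fib$-slope at most $\mu_\fib(\shG)-1/r^2$, and their $H$-slopes are bounded above. So $\shG$ is stable for the ample class $H+m\fib$ when $m\gg0$, and Langer's inequality applies.

Otherwise $\shG$ is an extension of two $\fib$-semistable torsion-free sheaves $\shG_1,\shG_2$ of the same $\fib$-slope and of ranks $r_1,r_2<r$. The class $\xi=c_1(\shG_1)/r_1-c_1(\shG_2)/r_2$ satisfies $\xi\cdot\fib=0$, so $\xi^2\leq0$ by the Hodge index theorem. By induction on the rank,
\[
\frac{\Delta(\shG)}r=\frac{\Delta(\shG_1)}{r_1}+\frac{\Delta(\shG_2)}{r_2}-\frac{r_1r_2}r\,\xi^2\geq0 . \qedhere
\]
\end{proof}

We say that a bundle with numerically trivial determinant is \emph{semistable on a fiber} if its pull-back to the normalization of each irreducible component of that fiber is semistable.

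\begin{proposition}\label{transfer}
Let $X\to B$ be a surjective morphism from a smooth complex projective surface to a curve, let $b\neq b'$ be points of $B$, and let $\shE$ be a flat bundle on $X$. Then almost all reductions have the following property. For every $e\geq0$, the bundle $F^{e*}\shE$ is semistable on the fiber over $b$ if and only if it is semistable on the fiber over $b'$.
\end{proposition}

\begin{proof}
By symmetry it is enough to prove one implication, and we may treat the components $D$ of the fiber over $b'$ one at a time. After blowing up points over $b'$ we may assume that $D$ is smooth. Let $r=\rk\shE$ and fix an integer $m>r|D^2|$. Choose a Kawamata cover $\psi:Y\to X$ with $\psi^*D=mD'$, and let $d$ be its degree. Then $D'\to D$ has total degree $d/m$, and $D'^2=dD^2/m^2$.

Choose a model of all these data, including the decomposition of the two fibers into components, over a ring $A$ which is smooth over $\ZZ$ and in which $r!\,d!$ is invertible. Every homomorphism $A\to k$ lifts to $W_2(k)$, hence so does every reduction of $Y$. None of these choices depends on $e$. Fix a reduction and put $\shG=F^{e*}\shE$. Its Chern classes are numerically trivial. Suppose that $\shG$ is semistable on the fiber over $b$.

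A saturated subsheaf $\shG_1\subset\shG$ is locally free, and it is a subbundle outside finitely many points. So it remains a subsheaf of $\shG$ on the normalization of each component over $b$, and it has degree $\leq0$ there. Summing with multiplicities we get $c_1(\shG_1)\cdot\fib\leq0$. Thus $\shG$ is semistable on the generic fiber of $X\to B$. Since $p>d$, (S2) shows that $\psi^*\shG$ is semistable on the generic fiber of $Y\to B$.

Assume that $\shG|_D$ is not semistable. Then it has a quotient bundle of some rank $s$ and of degree $\leq-1$. The pull-back $\shQ$ of this quotient to $D'$ has total degree $\leq-d/m$. Let $\shG'$ be the kernel of the surjection $\psi^*\shG\to\shQ$. It agrees with $\psi^*\shG$ on the generic fiber, so $\Delta(\shG')\geq0$ by Lemma \ref{bogomolov}. On the other hand, numerically
\[
c_1(\shG')=-sD',\qquad \operatorname{ch}_2(\shG')=-\deg\shQ+\frac s2D'^2 .
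\]
This gives the contradiction
\[
\Delta(\shG')=2r\deg\shQ-s(r-s)D'^2\leq\frac dm\Big(-2r+\frac{r^2|D^2|}m\Big)<0 . \qedhere
\]
\end{proof}

\section{Using quantum representations}\label{quantum}

We recall what we need from the $SU(2)$ Witten--Reshetikhin--Turaev theory at level $N-2$; see \cite{bhmv}, \cite[Chapters IV, V and XII]{turaev} or \cite[Chapter 5]{bk}. Put $u=\exp(\pi\sqrt{-1}/(2N))$. The \emph{colors} are the integers $0,\ldots,N-2$. A triple of colors is \emph{admissible} if its sum is even and at most $2N-4$, and no entry exceeds the sum of the other two.

Let $\Sigma$ be a compact connected oriented surface with a color on each boundary circle. Let $\Mod(\Sigma)$ be its mapping class group, the boundary being fixed pointwise. The theory provides a finite-dimensional complex vector space $V(\Sigma)$ with a projective action of $\Mod(\Sigma)$, which is a linear action if $\Sigma$ has genus zero. The following properties hold.
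\begin{itemize}
\item[(Q1)] For a pair of pants, $V(\Sigma)$ has dimension one if the three colors are admissible, and is zero otherwise.
\item[(Q2)] In genus zero, the Dehn twist along a boundary circle of color $a$ acts as the scalar $u^{a(a+2)}$.
\item[(Q3)] If $\Sigma$ is cut along disjoint simple closed curves into pieces $\Sigma_j$ of genus zero, then
\[
V(\Sigma)\cong\bigoplus_\kappa\bigotimes_jV(\Sigma_j,\kappa),
\]
where $\kappa$ runs through the colorings of these curves. A mapping class glued from classes $h_j\in\Mod(\Sigma_j)$ acts as $\bigoplus_\kappa\bigotimes_jh_j$. This holds exactly if $\Sigma$ has genus zero, and up to one overall scalar in general.
\end{itemize}
We write $T_c$ for the Dehn twist along $c$. By (Q2) and (Q3), $T_c^{4N}$ acts as a scalar for every $c$, and so does every boundary twist. Hence, if we close boundary circles with discs, each with one marked point, then the pure mapping class group of the marked surface acts linearly on $\End V(\Sigma)$ by conjugation. For point-pushing and the lantern relation we refer to \cite[Sections 4.2 and 5.1]{fm}.

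\begin{lemma}\label{fourholes}
Let $\Pi$ be a pair of pants with boundary colors $a_1,a_2,a_3$ and with a marked point $x$. Let $\Sigma$ be obtained by removing a disc around $x$ and giving the new boundary circle the color $1$. The projective action of $\pi_1(\Pi,x)$ on $V(\Sigma)$ by point-pushing lifts to a local system $\WW(a_1,a_2,a_3)$ on $\Pi$ of rank at most two, whose local monodromies have order dividing $2N$. The rank is two if and only if $(a_1,a_2,a_3)$ is interior. In this case the determinant is trivial and the local eigenvalues are $\exp(\pm\pi\sqrt{-1}\,(a_i+1)/N)$.
\end{lemma}

\begin{proof}
Let $c_1,c_2,c_3$ be the boundary circles of $\Pi$ and let $c_0$ be the new one. Choose curves $c_i'$ which separate $c_0$ and $c_i$ from the other two circles and satisfy the lantern relation
\[
T_{c_1'}T_{c_2'}T_{c_3'}=T_{c_0}T_{c_1}T_{c_2}T_{c_3}.
\]
With suitable orientations, the classes $T_{c_i'}T_{c_i}^{-1}$ push $x$ along three standard generators of $\pi_1(\Pi,x)$, which go around the $c_i$ and have product one. Put
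\[
g_i=u^{-1}\,T_{c_i'}T_{c_i}^{-1}\in GL(V(\Sigma)).
\]
The twist $T_{c_0}$ acts as $u^3$, so $g_1g_2g_3=1$. This defines the local system.

Now cut $\Sigma$ along $c_i'$. By (Q1) and (Q3), $V(\Sigma)$ has one basis vector for each color $a\in\{a_i-1,a_i+1\}$ such that $(a,a_j,a_l)$ is admissible, where $\{i,j,l\}=\{1,2,3\}$. Both values occur exactly when the triple is interior. On the vector for $a=a_i\pm1$ the operator $g_i$ acts as
\[
u^{-1+a(a+2)-a_i(a_i+2)}=u^{\pm2(a_i+1)} .
\]
All the claims follow.
\end{proof}

We would like to move a single point of color $1$ on a closed surface, but for reasons of parity the corresponding space is zero. So we move the two preimages of a point in an unramified double cover.

Let $\Sigma_g$ be a closed oriented surface of genus $g\geq2$. Choose a one-holed torus $T\subset\Sigma_g$, a non-separating simple closed curve inside $T$, and a non-separating simple closed curve $c_*$ outside $T$. Complete these two curves and $\partial T$ to a pants decomposition $\shP$ of $\Sigma_g$. Let $\Pi_0$ be the pair of pants inside $T$. Let $\eta_0\in H^1(\Sigma_g,\ZZ/2)$ be Poincar\'e dual to $c_*$, and let $\tilde\Sigma\to\Sigma_g$ be the corresponding connected double cover. It is glued from two copies of $\Sigma_g$ cut along $c_*$. Therefore every curve of $\shP$ has two lifts, every pair of pants $\Pi$ has two lifts $\Pi',\Pi''$, and $T$ has two lifts $T',T''$. We get a pants decomposition $\tilde\shP$ of $\tilde\Sigma$.

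Let $x\in\Sigma_g$ have the preimages $x',x''$. Let $V$ be the space of $\tilde\Sigma$ with discs around $x'$ and $x''$ removed, both boundary circles having color $1$. The group $\Gamma=\Mod(\Sigma_g,x)$ is the fundamental group of the complex moduli stack $\shM_{g,1}$, which is the universal curve over $\shM_g$. It acts transitively on the non-zero classes in $H^1(\Sigma_g,\ZZ/2)$. So the stabilizer $\Gamma'$ of $\eta_0$ corresponds to the finite \'etale cover $\shM'\to\shM_{g,1}$ which parametrizes triples $(C,x,\eta)$ with $0\neq\eta\in H^1(C,\ZZ/2)$. Each element of $\Gamma'$ has a unique lift to $\tilde\Sigma$ which fixes $x'$ and $x''$. In this way $\Gamma'$ acts on $\End V$, and we obtain a local system $\LL'$ on $\shM'$.

We say that a bundle of degree zero on a complex curve has \emph{type $N$} if the following holds for almost all reductions: it is semistable; it is strongly semistable if $p\equiv\pm1\bmod N$; and its first Frobenius pull-back is not semistable if $p\not\equiv\pm1\bmod N$. By (S1) a bundle of type $N$ is semistable.

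\begin{proposition}\label{typeN}
Let $C$ be a complex curve of genus $g$ and let $0\neq\eta\in H^1(C,\ZZ/2)$. Let $\shE$ be the flat bundle of the pull-back of $\LL'$ under $C\to\shM'$, $x\mapsto(C,x,\eta)$. Then $\shE$ has type $N$.
\end{proposition}

\begin{proof}
\emph{Step 1: a degeneration of $C$.}
Let $Z^\circ$ be the quotient of the Teichm\"uller space of $\Sigma_g$ by the kernel of $\Mod(\Sigma_g)\to Sp_{2g}(\ZZ/4)$. This is a smooth quasi-projective variety with a universal family of curves, and $\eta_0$ defines a locally constant class on the fibers. By transitivity, $(C,\eta)$ is the fiber over some point $w_1\in Z^\circ$.

Let $Z\supset Z^\circ$ be the normalization of the coarse moduli space of stable curves in the function field of $Z^\circ$. It is a projective variety. Pinching all curves of $\shP$ gives a point $w_0\in Z$. As $Z$ is normal, $Z^\circ$ has only one branch at $w_0$. So the points of $Z^\circ$ near $w_0$ come from points of Teichm\"uller space at which the curves of $\shP$ are short.

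Join $w_0$ and $w_1$ by an irreducible curve in $Z$, normalize it, and apply the stable reduction theorem. We obtain a family of stable curves $Y\to B$ over a curve $B$, and points $b_0,b_1\in B$ over $w_0,w_1$. The smooth fibers carry a locally constant non-zero class, and the fiber over $b_1$ is $(C,\eta)$. A smooth fiber near $b_0$, with its vanishing cycles and its class, is homeomorphic to $(\Sigma_g,\shP,\eta_0)$. The node over $b_0$ which belongs to $c\in\shP$ has a local equation $vv'=t^{m_c}$. After a further base change we may assume that $4N$ divides all $m_c$.

\emph{Step 2: a flat bundle on a projective surface.}
Let $U\subset Y$ be the union of the smooth fibers, and let $\LL_U$ be the pull-back of $\LL'$ under the classifying map $U\to\shM'$. We claim that every point of $Y$ has an analytic neighborhood $\Omega$ such that $\LL_U$ has finite monodromy on $\Omega\cap U$.

Indeed, the map $U\to\shM_{g,1}$ extends to $Y\to\overline{\shM}_{g,1}$. So for small $\Omega$ the fundamental group of $\Omega\cap U$ maps into an abelian subgroup of $\Gamma$ generated by Dehn twists along disjoint curves. The squares of these twists generate a subgroup of finite index in it. Each square lies in $\Gamma'$ and lifts to a product of Dehn twists along disjoint curves of $\tilde\Sigma\setminus\{x',x''\}$. Hence it acts with finite order on $\End V$, and the claim follows.

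Take a resolution of $Y$, isomorphic over $U$, in which the complement of $U$ is a simple normal crossing divisor. Then take a Kawamata cover whose multiplicities along this divisor are divisible by the orders of the local monodromies. We get a smooth projective surface $X$ and a surjection $X\to Y$, finite over $U$, such that the pull-back of $\LL_U$ has trivial monodromy around all boundary components. It therefore extends to a local system $\LL_X$ on $X$. Let $\shE_X$ be its flat bundle.

Every component of the fiber of $X\to B$ over $b_1$ is finite over $C$, and on its normalization $\shE_X$ is the pull-back of $\shE$. By (S2) and Proposition \ref{transfer}, we have for almost all reductions and all $e\geq0$:
\begin{equation}\label{equiv}
\begin{gathered}
F^{e*}\shE\text{ is semistable on }C\text{ if and only if}\\
F^{e*}\shE_X\text{ is semistable on the fiber over }b_0 .
\end{gathered}
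\end{equation}

\emph{Step 3: the fiber over $b_0$.}
Let $D$ be the normalization of a component of this fiber. Suppose first that $D$ maps to a point of $Y$, and choose $\Omega$ for this point as in Step 2. Let $\tilde\Omega\subset X$ be the connected component of the preimage of $\Omega$ which contains the image of $D$. It is a complex manifold, so the fundamental group of its part over $U$ surjects onto $\pi_1(\tilde\Omega)$. Hence $\LL_X$ has finite monodromy on $D$. Then $\shE_X|_D$ becomes trivial on a finite \'etale cover, and almost all its reductions are strongly semistable.

Otherwise $D$ dominates a component of the stable curve $Y_{b_0}$. This component, with its nodes removed, is a copy of $P=\PP^1\setminus\{0,1,\infty\}$, and it corresponds to a pair of pants $\Pi$ of $\shP$. Along a compact deformation retract of $P$, the family $Y\to B$ is differentiably a product with a disc. The loop around $b_0$ in this disc has monodromy $\prod_{c\in\shP}T_c^{m_c}$, the point $x$ lying in $\Pi$. The lift of this class is a product of $4N$-th powers of Dehn twists, so it acts trivially on $\End V$. Thus $\LL_U$ extends across $P$, and its restriction to $P$ is $\End V$ with the point-pushing action of $\pi_1(\Pi,x)$.

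The lift of such a push is the product of the corresponding pushes on $\Pi'$ and $\Pi''$. By (Q1), (Q3) and Lemma \ref{fourholes}, the restriction to $P$ is therefore $\End\VV_\Pi$, where
\begin{equation}\label{decomposition}
\VV_\Pi=\bigoplus_\kappa\WW(\kappa')\otimes\WW(\kappa'').
\end{equation}
Here $\kappa$ runs through the colorings of $\tilde\shP$ which are admissible on all pairs of pants other than $\Pi'$ and $\Pi''$, and $\kappa',\kappa''$ are the triples of boundary colors of $\Pi',\Pi''$. Note that the factor $u^{-1}$ in the proof of Lemma \ref{fourholes} does not depend on $\kappa$, so it disappears on $\End V$.

Let $\shV_\Pi$ be the bundle associated with $\VV_\Pi$ on the Fermat curve $\Phi$ of degree $2N$. Choose a curve with finite maps to $D$ and to $\Phi$ which are compatible with the maps to $\PP^1$. On this curve the pull-backs of $\LL_X$ and of the extension of $\phi^*\End\VV_\Pi$ agree outside finitely many points, hence everywhere. By (S2), for almost all reductions and all $e$, the bundle $F^{e*}\shE_X|_D$ is semistable if and only if $F^{e*}\End\shV_\Pi$ is. Every $\Pi$ occurs for some $D$. So \eqref{equiv} says that $F^{e*}\shE$ is semistable if and only if $F^{e*}\End\shV_\Pi$ is semistable for all $\Pi$.

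\emph{Step 4: conclusion.}
By \eqref{decomposition}, each $\shV_\Pi$ is a direct sum of tensor products of line bundles of degree zero and of bundles as in Corollary \ref{pieces}. By part (1) of that corollary and (S1), (S3), (S4), almost all reductions of $\End\shV_\Pi$ are semistable, and they are strongly semistable if $p\equiv\pm1\bmod N$. Hence the same holds for $\shE$.

Now let $j\not\equiv\pm1\bmod N$ be prime to $N$, and let $(a,a,1)$ be the triple from Corollary \ref{pieces}(2). We color $\tilde\shP$ as follows. The curve inside $T'$ gets the color $a$. The curves along a shortest path from $\Pi_0'$ to $\Pi_0''$ in the dual graph of $\tilde\shP$ get the color $1$; this path starts with $\partial T'$ and ends with $\partial T''$. All other curves get the color $0$.

Every pair of pants other than $\Pi_0',\Pi_0''$ then has the colors $(1,1,0)$ or $(0,0,0)$, which are admissible. We have $\kappa'=(a,a,1)$ and $\kappa''=(0,0,1)$, and $\WW(0,0,1)$ has rank one. So if $\shW$ is associated with $\WW(a,a,1)$, then $\End\shW$ is a direct summand of $\End\shV_{\Pi_0}$. For almost all reductions with $p\equiv j\bmod N$ the bundle $F^*\shW$ is not semistable. By (S4) and (S3), neither is $F^*\End\shV_{\Pi_0}$, and hence neither is $F^*\shE$.
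\end{proof}

\section{Main results}\label{results}

In this section $\shM_{g,1}\to\shM_g$ denotes the universal curve over $\ZZ$. If $\shE$ is a bundle on it and $C$ is a curve of genus $g$ over a field, we write $\shE_C$ for the pull-back of $\shE$ to $C$.

\begin{theorem}\label{main}
Let $g\geq2$ and $N\geq3$. There exist an integer $M\geq1$ and a vector bundle $\shE$ on $\shM_{g,1}\otimes\ZZ[1/M]$ such that the following holds for every curve $C$ of genus $g$ over an algebraically closed field $k$ in which $M$ is invertible.
\begin{enumerate}
\item The bundle $\shE_C$ is semistable of degree zero.
\item If $k$ has characteristic $p\equiv\pm1\bmod N$, then $\shE_C$ is strongly semistable.
\item If $k$ has positive characteristic $p\not\equiv\pm1\bmod N$, then $F^*\shE_C$ is not semistable.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\LL$ be the direct image of $\LL'$ on $\shM_{g,1}\otimes\CC$. By Deligne \cite{deligne}, local systems on a smooth complex variety are equivalent to algebraic vector bundles with a regular singular integrable connection. Our stack is the quotient of a smooth variety by a finite group, so $\LL$ defines an algebraic vector bundle $\shG$ on it. For a complex curve $C$, the bundle $\shG_C$ is by GAGA the direct sum, over all $\eta\neq0$, of the bundles in Proposition \ref{typeN}. So it has type $N$.

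Choose a model of $\shG$ on $\shM_{g,1}\otimes A$, where $A\subset\CC$ is finitely generated. Choose a smooth surjection $H\to\shM_g\otimes A$ from a scheme of finite type. Call a point of $H$ exceptional if one of (1), (2), (3) fails for $\shG$ on the corresponding geometric fiber, and let $E\subset H$ be the closure of the set of exceptional points.

Suppose that an irreducible component $E_0$ of $E$ dominates $\Spec A$. Its function field embeds into $\CC$ over $A$. This gives a complex curve $C$, and every non-empty affine open subset of $E_0$ carries a model of $(C,\shG_C)$. Since $\shG_C$ has type $N$, and by (S1), a non-empty open subset of $E_0$ contains no exceptional point. After removing the other components it is open in $E$, which contradicts the definition of $E$. So no component dominates $\Spec A$. After inverting a non-zero element of $A$ there are no exceptional points at all.

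Choose a homomorphism $A\to\overline\QQ$. Its image lies in $\shO_K[1/M]$ for a number field $K$ and an integer $M$, which we take divisible by the discriminant of $K$. Pull $\shG$ back to $\shM_{g,1}\otimes\shO_K[1/M]$, and let $\shE$ be its direct image under the finite \'etale map to $\shM_{g,1}\otimes\ZZ[1/M]$. Then $\shE_C$ is a direct sum, indexed by the homomorphisms $\shO_K\to k$, of bundles which satisfy (1), (2) and (3). By (S3) it satisfies them too.
\end{proof}

\begin{corollary}\label{density}
Let $C\to\Spec R$ be a smooth projective relative curve of genus $g\geq2$ over a domain of characteristic zero, and let $N\geq3$. There is a vector bundle on $C\otimes R[1/M]$ which is semistable on all fibers, and whose primes of strongly semistable reduction are exactly those of residue characteristic $p\equiv\pm1\bmod N$. Its rank and the integer $M$ depend only on $g$ and $N$.

If $R=\ZZ[1/m]$, these primes have density $2/\varphi(N)$. If $R=\shO_K[1/m]$ for a number field $K$, they have density at most $2[K:\QQ]/\varphi(N)$. So on the fixed curve $C$ the density of the primes where strong semistability fails tends to one as $N\to\infty$.
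\end{corollary}

\begin{proof}
Pull back the bundle of Theorem \ref{main} to $C\otimes R[1/M]$. The density for $\QQ$ is given by Dirichlet's theorem. In a number field $K$ the primes of degree one have density one. For such a prime over $p\nmid N$, the class of $p$ is the Frobenius element in $\operatorname{Gal}(K(\mu_N)/K)\subset(\ZZ/N)^\times$. This group has at least $\varphi(N)/[K:\QQ]$ elements, and Chebotarev's theorem gives the bound.
\end{proof}

The bundles constructed so far are not stable. This can be remedied if we allow an extension of the ground field.

\begin{corollary}\label{stable}
For every $N\geq3$, every complex curve $C$ of genus at least two carries a stable bundle of type $N$.
\end{corollary}

\begin{proof}
Start with a bundle $\shE$ of type $N$. By (S3) we may replace it by the sum of its Jordan--H\"older factors. By Narasimhan and Seshadri \cite{ns}, the stable bundles of degree zero are the flat bundles of the irreducible unitary representations of $\pi_1(C)$. So $\shE$ comes from a unitary representation. Let $G$ be the closure of its image, $G^0$ the identity component, and $C^0\to C$ the \'etale cover with group $G/G^0$. We use that every irreducible representation of a compact Lie group is a summand of a tensor product of copies of a faithful representation and its dual.

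The quotient $G^{\rm ad}$ of $G^0$ by its center is a product of adjoint simple groups. The tensor product $\rho_0$ of their complexified adjoint representations is faithful and irreducible. Choose an irreducible representation $\rho$ of $G$ whose restriction to $G^0$ contains $\rho_0$. Its flat bundle $\shE_\rho$ is stable. It is a summand of a tensor product of copies of $\shE$ and $\shE^\vee$, so it is strongly semistable for almost all reductions with $p\equiv\pm1\bmod N$.

Write $\shE|_{C^0}=\bigoplus\shE_i$ according to irreducible representations of $G^0$. Each $\End\shE_i$ comes from a representation of $G^{\rm ad}$. So it is a direct sum of summands of tensor products of copies of $\shE_{\rho_0}$ and its dual. In characteristic $p$, the tensor product of two semistable bundles whose ranks add up to at most $p$ is semistable \cite{imp}. Hence for almost all reductions we can argue as follows. If $F^*\shE_\rho$ is semistable, then so is $F^*\shE_{\rho_0}$, hence so are all $F^*\End\shE_i$ and all $F^*\shE_i$, and hence so is $F^*\shE$. This forces $p\equiv\pm1\bmod N$.
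\end{proof}

As in the case of Fermat curves, the dependence on $p$ can be read off from Hilbert--Kunz multiplicities.

\begin{corollary}\label{hk}
Let $R$ be the homogeneous coordinate ring of a projectively normal curve $C$ of genus at least two over $\QQ$, and let $N\geq3$. There are a homogeneous $R_+$-primary ideal $I$ and a rational number $e_0$ such that, for almost all $p$, the reduction $I_p$ satisfies $e_{HK}(I_p)\geq e_0$, with equality if and only if $p\equiv\pm1\bmod N$.
\end{corollary}

\begin{proof}
Let $\shG=\shE_C\oplus\shE_C^\vee$ with $\shE$ as in Theorem \ref{main}, and let $r=\rk\shG$. For $m\gg0$ the bundle $\shG^\vee(m)$ is generated by $r+1$ sections. Since $\det\shG$ is trivial, dualizing gives an exact sequence
\[
0\to\shG(-m)\to\shO_C^{r+1}\to\shO_C(d)\to0,\qquad d=rm .
\]
So $\shG$ is a twist of the syzygy bundle of $r+1$ forms of degree $d$, which generate an $R_+$-primary ideal $I$. By \cite[Theorem 3.6]{brennerhk}, see also \cite{trivedihk},
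\[
e_{HK}(I_p)=\frac{\deg C}2\Big(\sum r_i\nu_i^2-(r+1)d^2\Big).
\]
Here $r_i$ and $-p^e\nu_i\deg C$ are the ranks and slopes of the Harder--Narasimhan factors of the $e$-th Frobenius pull-back of the syzygy bundle, for $e\gg0$. We have $\sum r_i=r$ and $\sum r_i\nu_i=(r+1)d$. By the Cauchy--Schwarz inequality, $e_{HK}(I_p)\geq e_0:=(r+1)d^2\deg C/(2r)$, with equality exactly when there is only one factor, that is, when $\shG$ is strongly semistable.
\end{proof}

\begin{remark}
No prime is congruent to $\pm1$ modulo every $N$. But a direct sum can combine only finitely many of our bundles, and the primes congruent to $\pm1$ modulo the product of the corresponding $N$ then remain in $S$. We do not know whether there is a single semistable bundle for which $S$ is finite, or even of density zero.
\end{remark}

\end{document}
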